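\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ub}{\overline{U}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\can}{\mathrm{can}}

\title{Deeply ramified arboreal representations for postcritically finite endomorphisms of arbitrary normal projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a normal projective variety over a number field $K$, let $f$ be a finite endomorphism of $X$ that is postcritically finite, and let $a\in X(K)$. We prove that the iterated preimages of $a$ generate an extension of $K$ that is either finite or deeply ramified above some prime. In the second case it is infinitely wildly ramified there. No polarization and no hypothesis on reduction is needed. This proves the wild ramification conjecture of Bridy, Ingram, Jones, Juul, Levy, Manes, Rubinstein-Salzedo and Silverman in full. We also obtain deep ramification for postcritically finite rational maps of large topological degree, which may have points of indeterminacy.
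\end{abstract}

\section{Introduction}

Let $X$ be a normal projective variety over a number field $K$, and let $f\colon X\to X$ be a finite morphism of degree $d$. For $a\in X(K)$, put
\[
T_\infty(f,a)=\bigcup_{n\geqslant0}f^{-n}(a),\qquad K_n=K(f^{-n}(a)),\qquad K_\infty=\bigcup_{n\geqslant0}K_n .
\]
We call $f$ \emph{postcritically finite} (PCF) if there is a dense open subset of $X$ over which every iterate $f^n$ is \'etale. For $a$ in such a set, only finitely many primes ramify in $K_\infty$; see \cite{AHM} for polynomials and \cite[Theorem 3]{Bridy} for smooth $X$.

We call $K_\infty/K$ \emph{deeply ramified} above a prime $\mathfrak p\mid p$ if the valuation of the different of $K_n/K$ at a prime above $\mathfrak p$ tends to infinity, where $p$ has valuation $1$ (see \cite{CG}). This valuation is at most $1+v_p(e_n)$, where $e_n$ is the ramification index. Deep ramification therefore implies that $v_p(e_n)\to\infty$, which is to say that $K_\infty/K$ is \emph{infinitely wildly ramified} above $\mathfrak p$. It also implies that the root discriminant of $K_n$ tends to infinity.

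One reason for studying these towers was the hope that some of them would be infinite and tame. Bridy, Ingram, Jones, Juul, Levy, Manes, Rubinstein-Salzedo and Silverman \cite[Conjecture 6]{Bridy} conjectured that this never happens for a PCF morphism of degree $d\geqslant2$ on a smooth projective variety and a point outside its postcritical set. We prove their conjecture in a stronger form, which allows singular varieties and arbitrary base points.

\begin{theorem}\label{thm:main}
Let $X$ be a normal projective variety over a number field $K$, let $f\colon X\to X$ be a finite PCF morphism of degree $d$, and let $a\in X(K)$. If $\#f^{-n}(a)$ is bounded, then $K_\infty/K$ is finite. Otherwise $K_\infty/K$ is deeply ramified, and hence infinitely wildly ramified, above some prime of residue characteristic at most $d$.
\end{theorem}

We assume nothing about the action of $f$ on ample divisors. Thus the preimages of $a$ can have unbounded height, and there may be no canonical height or equidistribution theorem to use. We deduce Theorem \ref{thm:main} from two results with quite different proofs.

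The first concerns rational maps. For a dominant rational self-map $f$ of a variety of dimension $k$, let $\delta_{k-1}(f)=\lim_n(\deg f^n_*H)^{1/n}$, where $H$ is a general hyperplane section of a normal projective model. This dynamical degree does not depend on the model \cite{Dang}. One says that $f$ has \emph{large topological degree} if $\deg f>\delta_{k-1}(f)$.

\begin{theorem}\label{thm:large}
Let $U$ be a smooth quasi-projective variety of dimension $k\geqslant1$ over $K$, let $V\subseteq U$ be open, and let $f\colon V\to U$ be finite \'etale of degree $d>\delta_{k-1}(f)$. Then for every $a\in U(K)$, the extension $K_\infty/K$ is deeply ramified above some prime.
\end{theorem}

The second concerns maps with no critical divisor.

\begin{theorem}\label{thm:etale}
Let $X$ be a normal quasi-projective variety over $K$, let $f\colon X\to X$ be a finite morphism of degree $d$ that is \'etale in codimension one, and let $a\in X(K)$ be a smooth point. Then for every prime $p\mid d$, the field $K_\infty$ contains a $\Z_p$-extension of $K$. In particular, it is deeply ramified above some prime dividing $p$.
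\end{theorem}

For polynomials, the proof of Theorem \ref{thm:large} also locates the wild primes.

\begin{corollary}\label{cor:poly}
Let $f\in K[z]$ be a PCF polynomial of degree $d\geqslant2$, and let $a\in K$ be such that $T_\infty(f,a)$ is infinite. Then $K_\infty/K$ is deeply ramified above every prime dividing $d$.
\end{corollary}

The problem goes back to Aitken, Hajir and Maire \cite{AHM}, who bounded the discriminant of $f^n(z)-a$ from below for PCF polynomials with good reduction at a place $v\mid d$. Feiner \cite{Feiner} proved infinite wild ramification at such a place for postcritically bounded polynomials with potential good reduction, and asked whether the reduction hypothesis is necessary. Corollary \ref{cor:poly} removes it in the PCF case. For monic integral polynomials with inseparable reduction, Barcau and Pa\c{s}ol \cite{BP} showed that a single integral backward branch is either unramified or deeply ramified. Unicritical polynomials are treated in \cite{AHPW,LMT}, and higher ramification is studied in \cite{HJ}. For non-archimedean Lyapunov exponents on $\PP^1$, whose sign is the one-dimensional model for Proposition \ref{prop:local}, see \cite{FRL}. We do not know whether the degree hypothesis in Theorem \ref{thm:large} can be weakened to $d\geqslant2$.

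\subsection{Outline}
We first use the product formula to find a finite place at which the inverse branches of a map of large topological degree expand tangent vectors on average. We then suppose that the different is bounded at this place. We show that a $p$-adic disk in general position can then be expanded only by a bounded factor, however many inverse branches are applied to it. A distortion estimate produces many disks that violate this bound, which proves Theorem \ref{thm:large}. For Theorem \ref{thm:etale}, we show that the boundary of the preimage tree is a torsor under a torsion-free nilpotent group, and we study its abelianization by means of Frobenius weights. Finally, we show that a PCF morphism either is \'etale in codimension one away from a totally invariant divisor or has an iterate with a PCF factor of large topological degree. Three technical lemmas are proved in the appendix.

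\subsection{Notation}
We use the following conventions.
\begin{enumerate}[label=(\arabic*)]
\item Varieties are geometrically integral. The existence of a deeply ramified prime is unaffected by a finite extension of $K$ or by replacing $f$ with an iterate, and it passes from a Galois subextension to $K_\infty$.
\item For a place $v$ of $K$, we fix an embedding of $\Kb$ in $\C_v$, the completion of an algebraic closure of $K_v$. If $v\mid p$, then $|p|_v=1/p$ and $\Oc$ is the ring of integers of $\C_v$.
\item $\|\cdot\|_v$ is the sup norm at finite places and the Euclidean norm at infinite ones, and $h$ is the associated absolute logarithmic height. We write $n_v=[K_v:\Q_v]/[K:\Q]$. A tangent vector to $\PP^M$ at $x$, represented by $\dot x$, has norm $\|x\wedge\dot x\|_v/\|x\|_v^2$.
\item $G_F$ is the absolute Galois group of a field $F$, and $\chi$ is the $p$-adic cyclotomic character.
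\item In Sections \ref{sec:large}--\ref{sec:local}, $x_0=a$, and $x_{n+1}$ is chosen uniformly at random from $f^{-1}(x_n)$. We write $\E$ for expectation.
\end{enumerate}

\section{Preimages Under Maps of Large Topological Degree}\label{sec:large}

Let $f\colon V\to U$ and $a$ be as in Theorem \ref{thm:large}. Fix a smooth, projectively normal compactification $\Ub\subseteq\PP^M$ with hyperplane class $H$. We use the degree hypothesis only through the following lemma.

\begin{lemma}\label{lem:chow}
After replacing $f$ with an iterate, there are an integer $d'<d$ and finitely many forms $F_j(x,u)$ of bidegree $(d',d)$, with coefficients in $\Oc_K$, such that:
\begin{enumerate}[label=(\alph*)]
\item for $x\in U$, each $F_j(x,\cdot)$ is a scalar multiple of $\prod_{f(y)=x}(u\cdot y)$;
\item a point $x\in\Ub$ lies in $U$ if and only if $F_j(x,\cdot)\neq0$ for some $j$.
\end{enumerate}
\end{lemma}
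\begin{proof}
The rule $x\mapsto\prod_{f^n(y)=x}(u\cdot y)$ defines a morphism from $U$ to the projective space of forms of degree $d^n$ in $u$. As a rational map on $\Ub$, it is given by sections of $\Oc_{\Ub}(f^n_*H)$ with no common zero on $U$. Effective classes of bounded degree form a bounded subset of $N^1(\Ub)_{\mathbb R}$. Hence there are integers $m_n=O(\deg f^n_*H)$ for which $m_nH-f^n_*H-K_{\Ub}-(k+1)H$ is ample. Then $m_nH-f^n_*H$ is globally generated, by Kodaira vanishing and Castelnuovo--Mumford regularity. Multiply our sections by sections of this divisor, and then by forms of a fixed degree that cut out $\Ub\setminus U$. The resulting forms have degree $m_n+O(1)$ in $x$, which is less than $d^n$ for large $n$.
\end{proof}

Until the end of Section \ref{sec:local} we assume that $f$ satisfies the conclusion of Lemma \ref{lem:chow}. Put
\[
\theta=\frac{d'}{d}<1,\qquad \lambda_v(x)=\log^+\frac{\|x\|_v^{d'}}{\max_j\|F_j(x,\cdot)\|_v}.
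\]
The function $\lambda_v$ measures how close $x$ is to $\Ub\setminus U$.

\begin{lemma}\label{lem:heights}
The sequence $\E\,h(x_n)$ is bounded, and so is $\E\,\lambda_v(x_n)$ for each place $v$. If $\Gamma\subseteq U$ is a closed curve, then $\deg f^{-n}(\Gamma)\leqslant(d')^n\deg\Gamma$.
\end{lemma}
\begin{proof}
The height of a product of $d$ linear forms is the sum of their heights, up to $O(1)$. Thus $\sum_{f(y)=x}h(y)\leqslant d'h(x)+O(1)$. This gives $\E\,h(x_{n+1})\leqslant\theta\,\E\,h(x_n)+O(1)$, so $\E\,h(x_n)$ is bounded. Apply the product formula to a nonzero coefficient of some $F_j(x_n,\cdot)$. Since $f^{-n}(a)$ is Galois stable, we get $\sum_vn_v\E\,\lambda_v(x_n)\leqslant d'\,\E\,h(x_n)+O(1)$.

For the last claim we may take $n=1$ and $\Gamma$ irreducible. Choose $F_j$ not vanishing identically on $\Gamma$, and choose $u$ general. Counting multiplicities, each point of $f^{-1}(\Gamma)$ on the hyperplane $u\cdot y=0$ contributes a zero of $F_j(\cdot,u)$ on $\Gamma$. There are at most $d'\deg\Gamma$ such zeros.
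\end{proof}

We also need a local form of the height inequality. Let $\psi$ be an analytic map to $\PP^M$ from a closed polydisk centered at $0$ if $v$ is finite, or from a closed disk centered at $0$ if $v$ is infinite. Represent $\psi$ by a vector $\Psi$ of analytic functions with no common zero. Its \emph{characteristic} is
\[
T(\psi)=\mathfrak m(\Psi)-\log\|\Psi(0)\|_v .
\]
Here $\mathfrak m(\Psi)$ is the logarithm of the Gauss norm if $v$ is finite, and the mean of $\log\|\Psi\|_v$ over the boundary circle if $v$ is infinite. The characteristic is nonnegative and does not increase when the radius is decreased.

\begin{lemma}\label{lem:T}
Suppose that $\psi$ takes values in $U$ and has $d$ distinct lifts $\psi_1,\dots,\psi_d$ under $f$. Then
\[
\frac1d\sum_{i=1}^dT(\psi_i)\leqslant\theta\,T(\psi)+\lambda_v(\psi(0))+O(1),
\]
with a constant independent of $\psi$.
\end{lemma}
\begin{proof}
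Choose $j$ maximizing $\|F_j(\Psi(0),\cdot)\|_v$. We have $F_j(\Psi,u)=s\prod_i(u\cdot\Psi_i)$, where $s$ is analytic because the coefficients of the product have no common zero. Since $\mathfrak m(s)\geqslant\log|s(0)|_v$, Gauss's lemma or its archimedean version gives
\[
\sum_iT(\psi_i)\leqslant\mathfrak m(F_j(\Psi,\cdot))-\log\|F_j(\Psi(0),\cdot)\|_v+O(1)\leqslant d'\,T(\psi)+\lambda_v(\psi(0))+O(1).\qedhere
\]
\end{proof}

We can now find the place at which we will work.

\begin{proposition}\label{prop:expansion}
There is a finite place $v$ of $K$ such that
\begin{equation}\label{eq:expansion}
\limsup_{n\to\infty}\frac1n\,\E\log^+\bigl\|Df^n(x_n)^{-1}\bigr\|_v>0 .
\end{equation}
\end{proposition}
\begin{proof}
Let $\xi_0$ be a nonzero $K$-rational tangent vector to $U$ at $a$, and put $\xi_n=Df^n(x_n)^{-1}\xi_0$. The product formula and Lemma \ref{lem:heights} give
\begin{equation}\label{eq:product}
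\sum_vn_v\,\E\log\|\xi_n\|_v\geqslant-2\,\E\,h(x_n)\geqslant-O(1).
\end{equation}
For some finite set of places $S$, the finite \'etale map $f$, the inclusions $V\subseteq U\subseteq\PP^M$, the point $a$ and the vector $\xi_0$ all extend over $\Oc_{K,S}$. Then $\|\xi_n\|_v\leqslant1$ for all $n$ and all $v\notin S$.

Let $v$ be infinite. Choose a curve $\Gamma\subseteq U$ that is smooth at $a$ and tangent to $\xi_0$, and an embedding $\psi_0$ of a small disk in $\Gamma(\C_v)$ with $\psi_0(0)=a$ and $\psi_0'(0)=\xi_0$. Let $\psi_n$ be its lift under $f^n$ through $x_n$. By Lemmas \ref{lem:heights} and \ref{lem:T}, $\E\,T(\psi_n)$ is bounded. The $d^n$ possible lifts have disjoint images in $f^{-n}(\Gamma)$, so their mean Fubini--Study area is $O(\theta^n)$. The functions $\log\|\Psi_n\wedge\Psi_n'\|_v$ and $\log\|\Psi_n\|_v$ are subharmonic. Averaging over the disk and using the concavity of the logarithm, we get
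\[
\log\|\xi_n\|_v\leqslant\tfrac12\log\operatorname{Area}(\psi_n)+2T(\psi_n)+O(1).
\]
Hence $\E\log\|\xi_n\|_v\leqslant\frac n2\log\theta+O(1)$. By (\ref{eq:product}), one of the finite places in $S$ satisfies (\ref{eq:expansion}).
\end{proof}

\section{Disks Over Fields of Bounded Different}\label{sec:disks}

Fix a finite place $v\mid p$. Let $L\subseteq\C_v$ be an algebraic extension of $K_v$ containing $\Q_p^{\mathrm{ur}}$. We assume that there is an integer $c\geqslant0$ such that $p^c$ lies in the different of $E/\Q_p$ for every finite extension $E$ of $\Q_p$ in $L$.

We express this condition in terms of Fontaine's first-order thickening of $\Oc$; see \cite{Fontaine} and its appendix by Colmez. Let $\vartheta\colon A_{\inf}\to\Oc$ be Fontaine's map, let $\varpi$ generate its kernel, and put
\[
A=A_{\inf}/\varpi^2,\qquad B=A[1/p],\qquad I=\C_v\varpi\subseteq B,\qquad A_c=A+p^{-c}\Oc\varpi .
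\]
Then $A_c$ is a $p$-adically complete, Galois stable subring of $B$. We give $I$ the norm with $|\varpi|=1$. If $\varepsilon$ is a compatible system of primitive $p$-power roots of unity, then $[\varepsilon]-1\in I$ has norm $p^{-1/(p-1)}$, and Galois acts on it through $\chi$.

By Hensel's lemma, the map $\vartheta\colon B\to\C_v$ has a unique $\Q_p$-algebra section $z\mapsto z^{\can}$ over $\overline{\Q}_p$, and this section is Galois equivariant. We need two facts about it. First,
\begin{equation}\label{eq:shallow}
z^{\can}\in A_c\quad\text{for all }z\in\Oc_L .
\end{equation}
Indeed, suppose that $\Oc_E=\Z_p[z]$, that $P$ is the minimal polynomial of $z$, and that $\tilde z\in A$ lifts $z$. Then $z^{\can}=\tilde z-P(\tilde z)/P'(z)$, and $P'(z)$ generates the different. In particular, $A_c$ is an $\Oc_L$-algebra. Second, if $t$ is a root of unity whose order has $p$-part $p^b$ with $b\geqslant1$, then
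\begin{equation}\label{eq:root}
t^{\can}=\tilde t+\tau\quad\text{with}\quad\tilde t\in A,\quad\tau\in I,\quad|\tau|\geqslant p^{b-1}.
\end{equation}
This holds because the canonical lift of $\zeta_{p^b}$ is $[\varepsilon^{1/p^b}]\bigl(1-p^{-b}([\varepsilon]-1)\bigr)$, while roots of unity of order prime to $p$ lift to $A$.

A subset of $\PP^M(\C_v)$ is \emph{semialgebraic} if it is a finite Boolean combination of sets $\{|Q_1|_v\leqslant|Q_2|_v\}$, where $Q_1$ and $Q_2$ are forms of equal degree. An \emph{$L$-disk} is an analytic map $\Delta$ from the closed unit disk to $U$, defined over a finite extension of $K_v$ in $L$. We say that $\Delta$ \emph{cuts} a set $\Sigma$ if $\Delta(\Oc)$ meets both $\Sigma$ and its complement. An analytic function without zeros on a disk has constant absolute value. Therefore, if $\Delta$ cuts a semialgebraic set, one of the forms defining that set has an isolated zero on $\Delta$.

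The essential feature of the next result is that $\kappa$ does not depend on $m$.

\begin{proposition}\label{prop:disk}
There is a constant $\kappa$, depending only on $L$ and $k$, with the following property. For all $m\geqslant1$ and $R\geqslant0$ there is a finite family $\mathcal S(m,R)$ of semialgebraic sets such that if $\Delta$ is an $L$-disk that cuts no member of $\mathcal S(m,R)$, with $\lambda_v(\Delta(0))\leqslant R$ and $f^{-m}(\Delta(0))\subseteq U(L)$, then
\[
\bigl\|Df^m(y)^{-1}\Delta'(0)\bigr\|_v\leqslant\kappa\quad\text{for all }y\in f^{-m}(\Delta(0)).
\]
\end{proposition}
\begin{proof}
We may assume that $R$ is an integer multiple of $\log p$. The residue field of $L$ is $\overline{\F}_p$. Choose finitely many hyperplanes over $\Oc_L$ such that any $d^m+1$ points of $\PP^M(\overline{\F}_p)$ avoid the reduction of one of them. The complement of each hyperplane is an affine space over $\Oc_L$, and at its integral points the norm of a tangent vector is the sup norm.

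Fix one of these affine charts. Let $Y$ be the Zariski closure in $(\mathbb A^M)^{d^m+1}$ of the set of tuples $z=(x,y_1,\dots,y_{d^m})$ for which $x\in U$ and the $y_i$ enumerate $f^{-m}(x)$. This closed set is defined over $L$, is symmetric in the $y_i$, and is \'etale over $U$ wherever $x\in U$. Put
\[
Y_R=\{z\in Y(\Oc)\mid x\in U\text{ and }\lambda_v(x)\leqslant R\}.
\]
By Lemma \ref{lem:chow}(b) and the Nullstellensatz, the largest Jacobian minor of $Y$ of size equal to its codimension is bounded below on $Y_R$. For the same reason, the inverse of $T_zY\to T_xU$ has norm at most some constant $C(m,R)$ on $Y_R$.

Let $\Sigma$ be the set of first components $x$ of those points of $Y_R$ that lift to $Y(A_c)$. It is semialgebraic by Lemma \ref{lem:semialg} and quantifier elimination. We take $\mathcal S(m,R)$ to consist of these sets, one for each chart.

Now let $\Delta$ be as in the statement, and choose a chart in which $\Delta(0)$ and its preimages are integral. By (\ref{eq:shallow}), the canonical lifts show that $\Delta(0)\in\Sigma$. Hence $\Delta(\Oc)\subseteq\Sigma$. In particular, the coordinates of $\Delta$ are power series over $\Oc_L$.

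Let $b$ be large and put $F=L(\mu_{p^b})$. Let $t=\omega\zeta_{p^b}$, where $\omega$ is a root of unity of order prime to $p$, and let $x=\Delta(t)\in U(F)$. Choose $z\in Y_R$ above $x$ with a lift $\tilde z\in Y(A_c)$. Write the first component of $\tilde z$ as
\[
\tilde x=x^{\can}+\eta,\qquad\eta\in T_xU\otimes I .
\]
Transport the sup norm on $T_zY$ to $T_xU\otimes\C_v$. The resulting norm is
\[
\nu(\xi)=\max\Bigl\{\|\xi\|_v,\ \max_{f^m(y)=x}\|Df^m(y)^{-1}\xi\|_v\Bigr\},
\]
which is $G_F$-invariant. If $\sigma\in G_F$, then after reordering the $y_i$, the point $\sigma\tilde z$ is another lift of $z$ in $Y(A_c)$. Thus $\nu(\sigma\eta-\eta)\leqslant p^c$. Lemma \ref{lem:tate} now gives
\[
\nu(\eta)\leqslant p^{b+c+c_1},
\]
where $c_1$ depends only on $L$ and $k$.

On the other hand, (\ref{eq:root}) gives $x^{\can}=\Delta(t^{\can})=\Delta(\tilde t)+\Delta'(t)\tau$. The points $\Delta(\tilde t)$ and $\tilde x$ of $U(B)$ both lift $x$ and have coordinates in $A_c$. Their difference $\eta+\Delta'(t)\tau$ therefore has $\nu$-norm at most $C(m,R)p^c$. It follows that
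\[
p^{b-1}\nu(\Delta'(t))\leqslant\max\bigl\{p^{b+c+c_1},\ C(m,R)p^c\bigr\}.
\]
Put $\kappa=p^{c+c_1+1}$. For $b$ large enough in terms of $m$ and $R$, we have $\nu(\Delta'(t))\leqslant\kappa$ for every $\omega$.

It remains to pass to $t=0$. Pulling back $f^m$ along $\Delta$ gives a finite \'etale cover of the unit disk, and this cover maps into our chart. Let $g$ be a coordinate function of the chart. The characteristic polynomial of $dg/dt$ on the cover has analytic coefficients $s_i(t)$, and $|s_i(t)|_v\leqslant\kappa^i$ at the points $t=\omega\zeta_{p^b}$. These points lie in infinitely many residue classes, so $s_i$ has Gauss norm at most $\kappa^i$. Hence $|dg/dt|_v\leqslant\kappa$ at every point above $0$.
\end{proof}

\section{From Expansion to Deep Ramification}\label{sec:local}

We continue with a fixed finite place $v\mid p$. To use Proposition \ref{prop:disk}, we need disks of definite size through the points $x_n$. We begin with coordinates in which to control the inverse branches.

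Since $\Ub$ is smooth and projective, the implicit function theorem gives $r_0\in p^{\Z}$, with $r_0<1$, such that the following holds. For every algebraic point $x$, the closed chordal ball of radius $r_0$ about $x$ in $\Ub$ is mapped isometrically onto a polydisk by $k$ of the affine coordinates centered at $x$. Let $\phi_x$ be the inverse map. It is defined over $K_v(x)$ and has characteristic $0$. By Lemma \ref{lem:chow}(b), the ball of radius $r_0e^{-\lambda_v(x)}$ about $x\in U$ lies in $U$.

There is a constant $\rho\in p^{\Z}$, with $\rho<1$ and depending only on $p$ and $d$, such that every finite \'etale cover of degree $d$ of a polydisk of radius $r$ splits over the concentric polydisk of radius $\rho r$. For disks this is the theorem of Dwork--Robba \cite{DR} and L\"utkebohmert \cite{Lut}. For polydisks, expand a function on the cover along a formal section at $0$. Restricting to the lines through $0$ bounds all the homogeneous parts uniformly at radius $\rho r$, so the series converges after decreasing $\rho$.

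\begin{lemma}\label{lem:branch}
There are a constant $C_1$ and, for all $j\geqslant0$ and $\ell\geqslant1$, a function $Z(j,\ell)\geqslant0$ of $x_{j+\ell}$ with $\E\,Z(j,\ell)\leqslant C_1$, such that the following holds. In the charts $\phi_{x_j}$ and $\phi_{x_{j+\ell}}$, the branch of $f^{-\ell}$ sending $x_j$ to $x_{j+\ell}$ is analytic and bounded by $r_0$ on the polydisk of radius $\rho^\ell e^{-Z(j,\ell)}$.
\end{lemma}
\begin{proof}
Put $r=r_0e^{-\lambda_v(x_j)}$. The lift of $\phi_{x_j}$ under $f^i$ through $x_{j+i}$ is defined on the polydisk of radius $\rho^ir$. Let $T_i$ be its characteristic there. Then $T_0=0$, and Lemmas \ref{lem:heights} and \ref{lem:T} give $\E\,T_{i+1}\leqslant\theta\,\E\,T_i+O(1)$. So $\E\,T_\ell$ is bounded independently of $j$ and $\ell$.

Represent the $\ell$th lift by $\Psi$ with $\|\Psi(0)\|_v=1$. By the Schwarz lemma, $\|\Psi-\Psi(0)\|_v\leqslant r_0$ on the polydisk of radius $r_0e^{-T_\ell}\rho^\ell r$. We can therefore take $Z(j,\ell)=\lambda_v(x_j)+T_\ell-2\log r_0$.
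\end{proof}

\begin{proposition}\label{prop:local}
If (\ref{eq:expansion}) holds at $v$, then $K_\infty/K$ is deeply ramified above $v$.
\end{proposition}
\begin{proof}
Suppose not. Then $L=K_\infty K_v\Q_p^{\mathrm{ur}}$ satisfies the assumptions of Section \ref{sec:disks}, and every iterated preimage of $a$ lies in $U(L)$. We drop $v$ from the norms.

\smallskip
\underline{Step 1: Choosing a time scale.} Put $w(j,\ell)=\log^+\|Df^\ell(x_{j+\ell})^{-1}\|$. By the chain rule and Lemma \ref{lem:branch},
\[
w(j,\ell+\ell')\leqslant w(j,\ell)+w(j+\ell,\ell'),\qquad w(j,\ell)\leqslant\ell\log(1/\rho)+Z(j,\ell).
\]
Choose $\gamma_0>0$ and a sequence of integers $n\to\infty$ along which $\E\,w(0,n)\geqslant\gamma_0n$ and all the limits
\[
W(\ell)=\lim\frac1n\sum_{j<n}\E\,w(j,\ell)
\]
exist. The function $W$ is subadditive. Cutting $[0,n]$ into blocks of length $\ell$ and averaging over the $\ell$ possible offsets shows that $W(\ell)\geqslant\gamma_0\ell$. Hence $\gamma=\inf W(\ell)/\ell=\lim W(\ell)/\ell$ is positive. Fix $\ell$ with $W(\ell)+2C_1\leqslant\frac32\gamma\ell$, and put $\beta=\gamma\ell/6$.

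Let $N$ be a large integer. Since $2W(N\ell)-N(W(\ell)+2C_1)\geqslant3\beta N$, there is an index $j$ such that
\begin{equation}\label{eq:window}
\E\Bigl[\,2w(j,N\ell)-\sum_{i<N}(w_i+2Z_i)\Bigr]\geqslant2\beta N,
\end{equation}
where $w_i=w(j+i\ell,\ell)$ and $Z_i=Z(j+i\ell,\ell)$. Write $z_i=x_{j+i\ell}$.

\smallskip
\underline{Step 2: Good times.} For each possible value of $z_0$, choose an $L$-rational unit tangent vector $\xi_0$ at $z_0$ at which the derivatives of all the branches of $f^{-N\ell}$ attain their operator norms. This only requires the reduction of $\xi_0$ to avoid finitely many hyperplanes over $\overline{\F}_p$. Put
\[
\xi_i=Df^{i\ell}(z_i)^{-1}\xi_0,\qquad u_i=\log\frac{\|\xi_{i+1}\|}{\|\xi_i\|},\qquad y_i=2u_i-w_i-2Z_i .
\]
We have $u_i\leqslant w_i$, so $y_i\leqslant u_i$ and $y_i\leqslant\ell\log(1/\rho)$. Also $(\sum_{i<N}u_i)^+=w(j,N\ell)$, so (\ref{eq:window}) gives $\E(\sum_{i<N}y_i)^+\geqslant2\beta N$.

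Following Pliss \cite{Pliss}, call a time $n\in\{1,\dots,N\}$ \emph{good} if
\[
\sum_{i\leqslant l<n}y_l\geqslant\beta(n-i)\quad\text{for all }0\leqslant i<n .
\]
The running maximum of the sums $\sum_{l<n}(y_l-\beta)$ increases only at good times, and then by at most $\ell\log(1/\rho)$. The expected number of good times is therefore at least $\alpha N$, where $\alpha=\beta/(\ell\log(1/\rho))$ is independent of $N$.

\smallskip
\underline{Step 3: A disk at each good time.} Let $n$ be good. Choose $s\in p^{\Z}\subseteq\Q_p$ with $\rho^{2\ell}/p<\|s\xi_n\|\leqslant\rho^{2\ell}$. Put
\[
r_i'=\rho^\ell e^{-Z_i},\qquad b_i=\|s\xi_i\|,\qquad M_i=\exp\sum_{i\leqslant l<n}(w_l-u_l)\geqslant1 .
\]
For $i<n$, the definition of a good time gives $\sum_{i\leqslant l<n}(2u_l-w_l)\geqslant2Z_i$, and hence
\begin{equation}\label{eq:pliss}
b_iM_i\leqslant(r_i')^2 .
\end{equation}
Work in the charts $\phi_{z_i}$, and let $G_i$ be the branch of $f^{-\ell}$ from $z_i$ to $z_{i+1}$. For $|t|\leqslant1$, define $\Delta_0(t)=ts\xi_0$ and $\Delta_{i+1}=G_i\circ\Delta_i$. We claim that $\Delta_i$ is defined for $i\leqslant n$ and that
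\[
\|\Delta_i(t)-ts\xi_i\|\leqslant b_i/M_i .
\]
Suppose this holds for some $i<n$. Then $\|\Delta_i(t)\|\leqslant b_i\leqslant r_i'$, so $\Delta_{i+1}$ is defined. By Lemma \ref{lem:branch} and Cauchy's estimates, the nonlinear part of $G_i$ at $\Delta_i(t)$ has norm at most $(b_i/r_i')^2$. Using (\ref{eq:pliss}) and $w_i\geqslant0$, we get
\[
\|\Delta_{i+1}(t)-ts\xi_{i+1}\|\leqslant\max\bigl\{e^{w_i}b_i/M_i,\ (b_i/r_i')^2\bigr\}=e^{w_i}b_i/M_i=b_{i+1}/M_{i+1}.
\]
This proves the claim. Thus $\Delta_n$ is an $L$-disk centered at $z_n$, with derivative $s\xi_n$ of norm greater than $\rho^{2\ell}/p$. Both this disk and the property that $n$ is good depend only on $z_n$.

\smallskip
\underline{Step 4: Counting.} Choose $m_0\geqslant1$ with $e^{\beta m_0}>p\kappa\rho^{-2\ell}$. Let $m>m_0$ and $R>0$. Call a good time $n$ \emph{regular} if $\lambda_v(z_n)\leqslant R$ and $\Delta_n$ cuts no member of $\mathcal S(i\ell,R)$ for $m_0\leqslant i\leqslant m$.

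If $n$ is regular, then Proposition \ref{prop:disk} gives $\|\xi_{n+i}\|\leqslant p\kappa\rho^{-2\ell}\|\xi_n\|$ for $m_0\leqslant i\leqslant m$. If $n+i$ were good, we would have $\|\xi_{n+i}\|\geqslant e^{\beta i}\|\xi_n\|$. So there is no good time in $[n+m_0,n+m]$. Any $m$ consecutive times therefore include at most $m_0$ regular ones, and there are at most $m_0(N/m+1)$ regular times in all.

We now bound the good times that are not regular. By Lemma \ref{lem:heights}, the probability that $\lambda_v(z_n)>R$ is at most $C_2/R$, for a constant $C_2$. Next fix $z_0$ and $n$. The line through $\xi_0$ in the chart $\phi_{z_0}$ lies on a curve $\Gamma$ that is a component of a linear section of $U$, so $\deg\Gamma\leqslant\deg\Ub$. The disks $\Delta_n$ for different values of $z_n$ are distinct sections of an \'etale cover over concentric disks in $\Gamma$. They are therefore disjoint subsets of $f^{-n\ell}(\Gamma)$. By B\'ezout's theorem and Lemma \ref{lem:heights}, a given form $Q$ has an isolated zero on at most $(d')^{n\ell}\deg Q\deg\Ub$ of them. There are $d^{n\ell}$ equally likely values of $z_n$. Hence the probability that $n$ is good and $\Delta_n$ cuts one of our sets is $O_{m,R}(\theta^{n\ell})$.

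Summing over $n$ gives
\[
\alpha N\leqslant\Bigl(\frac{m_0}{m}+\frac{C_2}{R}\Bigr)N+O_{m,R}(1),
\]
with an implied constant independent of $N$. Choose $m$ and $R$ so that $m_0/m+C_2/R<\alpha$. Letting $N\to\infty$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Replace $f$ with an iterate as in Lemma \ref{lem:chow}, and apply Propositions \ref{prop:expansion} and \ref{prop:local}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
Let $U\subseteq\mathbb A^1$ be the complement of the postcritical set. After extending $K$, conjugating, and replacing $a$ with a preimage, we may assume that $f$ is monic and $a\in U(K)$. Since $\delta_0(f)=1$, we may pass to an iterate satisfying Lemma \ref{lem:chow}. If $\gamma_1,\dots,\gamma_{d-1}$ are the critical points, then
\[
\prod_{f^n(y)=a}f'(y)=\pm d^{d^n}\prod_i\bigl(f^n(\gamma_i)-a\bigr).
\]
The last product takes only finitely many values, all nonzero. Hence $\E\log|f'(x_n)|_v=\log|d|_v+O(d^{-n})$, and so $\E\log|(f^n)'(x_n)|_v=n\log|d|_v+O(1)$. The points $x_n$ are $v$-adically bounded, so (\ref{eq:expansion}) holds at every $v\mid d$.
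\end{proof}

\section{Endomorphisms \'Etale in Codimension One}\label{sec:etale}

Let $X$, $f$ and $a$ be as in Theorem \ref{thm:etale}, and let $U$ be the smooth locus of $X$. By purity, $f$ is \'etale over $U$, and $V=f^{-1}(U)$ is an open subset of $U$ with the same fundamental group. Put $\Pi=\pi_1(U_{\Kb},a)$. Let $\widehat X$ be the normalization of $X_{\Kb}$ in the universal pro-\'etale cover of $U_{\Kb}$.

The composite of $\widehat X\to X_{\Kb}$ with $f$ is again a universal cover over $U_{\Kb}$. So $f$ lifts to an automorphism $\hat f$ of $\widehat X$. The formula $\varphi(g)=\hat fg\hat f^{-1}$ defines an injective endomorphism of $\Pi$, and the cover $f^n$ corresponds to the subgroup $\varphi^n(\Pi)$ of index $d^n$.

The group $\Pi$ is topologically finitely generated. By a theorem of Reid \cite[Theorem A]{Reid}, the set
\[
C=\{g\in\Pi\mid\varphi^n(g)\to1\}
\]
is a closed normal subgroup and $\Pi=C\rtimes\Pi_+$, where $\Pi_+=\bigcap_n\varphi^n(\Pi)$ and $\varphi$ restricts to an automorphism of $\Pi_+$. In particular, $[C:\varphi(C)]=d$. By the structure theorem of Gl\"ockner and Willis \cite[Theorem B]{GW}, in the form given in \cite{Reid}, $C$ is an open subgroup of a direct product of a group of finite exponent and finitely many nilpotent uniform pro-$p$ groups. These two results were applied to self-embeddings of discrete groups by van Limbeek \cite{vL}. In our setting the factor of finite exponent does not contribute.

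\begin{lemma}\label{lem:torsion}
The group $C$ is torsion-free.
\end{lemma}
\begin{proof}
We may work over $\C$. For $x\in X(\C)$, let $C_x$ be the stabilizer in $C$ of a point of $\widehat X$ above $x$. By Lemma \ref{lem:strata}, these groups lie in finitely many $\Pi$-conjugacy classes. The set where $C_x$ is infinite is thus a finite union of images of fixed loci, so it is closed. It is disjoint from $U$. It equals its own preimage under $f$, because $\varphi(C_x)=C_{f(x)}\cap\varphi(C)$ for compatible choices of lifts. After removing this set, we may assume that every $C_x$ is finite. Some open normal subgroup of $\Pi$ then meets all the $C_x$ trivially.

Suppose that $g\in C$ has prime order $p$. After replacing $g$ with $\varphi^n(g)$ for large $n$, the group $G=\langle g\rangle$ acts freely on $\widehat X$. We claim that the map on \'etale cohomology
\begin{equation}\label{eq:surj}
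H^*(\widehat X/G,\F_p)\longrightarrow H^*(\widehat X,\F_p)
\end{equation}
is surjective. The open normal subgroups $N\subseteq\Pi$ with $\varphi(N)\subseteq N$ form a basis of neighborhoods of $1$. So every class in $H^*(\widehat X,\F_p)$ lies in the image $J$ of $H^*(\widehat X/N,\F_p)$ for some such $N$. The group $J$ is finite and stable under the automorphism $\hat f^*$, so $J=(\hat f^n)^*J$ for all $n$. For large $n$ we have $\varphi^n(G)\subseteq N$, and then $\hat f^n$ descends to a morphism $\widehat X/G\to\widehat X/N$. Hence $J$ lies in the image of (\ref{eq:surj}), as claimed.

It follows that $G$ acts trivially on $H^*(\widehat X,\F_p)$. The Hochschild--Serre spectral sequence for $\widehat X\to\widehat X/G$ then has second page $H^*(G,\F_p)\otimes H^*(\widehat X,\F_p)$. Both factors consist of permanent cycles, so the sequence degenerates. Thus $H^i(\widehat X/G,\F_p)\neq0$ for every $i$. But $\widehat X/G$ is an inverse limit of finite covers of $X$, so its cohomology vanishes in degrees above $2\dim X$. This is a contradiction.
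\end{proof}

The last part of the following proof is a weight argument in the manner of Katz and Lang \cite{KL}.

\begin{proof}[Proof of Theorem \ref{thm:etale}]
By Lemma \ref{lem:torsion}, $C$ is a finite product of finitely generated, torsion-free, nilpotent pro-$p$ groups $C_p$, for distinct primes $p$. Let $p\mid d$. Then $C_p\neq1$, so $\Lambda=C_p^{\mathrm{ab}}/\text{torsion}$ is a free $\Z_p$-module of finite positive rank.

We first check that $C$ is normal in $\pi_1(U,a)=\Pi\rtimes G_K$. The group $C$ acts trivially on a finite $\Pi$-set if and only if that set is a pullback by $\varphi^n$ for every $n$. One direction holds because $\varphi$ is an automorphism of $\Pi/C$. The other holds because all $\Pi$-sets of a given size are trivial on a single open subgroup. Now pullback by $\varphi$ is the operation of pulling a cover back by $f$ and extending it from $V$ to $U$. This operation is defined over $K$, so $C$ is normal.

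The group $C$ acts simply transitively on $\partial T=\varprojlim f^{-n}(a)\cong\Pi/\Pi_+$. Dividing by the kernel of $C\to\Lambda$ gives a $\Lambda$-torsor on which $\pi_1(U,a)$ acts by affine maps. This action defines an extension of lisse $\overline{\Q}_p$-sheaves on $U$,
\begin{equation}\label{eq:ext}
0\longrightarrow\mathcal L\longrightarrow\mathcal E\longrightarrow\overline{\Q}_p\longrightarrow0,\qquad\mathcal L_a=\Lambda\otimes\overline{\Q}_p .
\end{equation}
The group $C$ acts trivially on $\Lambda$ and acts on the torsor by all translations. So the pushout of (\ref{eq:ext}) to any nonzero quotient of $\mathcal L$ is geometrically nonsplit. All these representations factor through the action on $\partial T$. In particular, the character $\det\Lambda\colon G_K\to\Z_p^\times$ factors through $\operatorname{Gal}(K_\infty/K)$. We show that it has infinite order.

Choose a prime $\mathfrak l$ of residue characteristic greater than $d$ at which $a$, the inclusion $V\subseteq U$, the finite \'etale map $V\to U$, and a normal crossings compactification of $U$ all have good reduction. The Galois groups of the covers $f^n$ have order prime to the residue characteristic. Hence (\ref{eq:ext}) specializes to the fiber $U_{\mathfrak l}$ with the same geometric monodromy group \cite[Expos\'e XIII]{SGA}.

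Fix an isomorphism $\iota\colon\overline{\Q}_p\cong\C$. Every lisse sheaf on $U_{\mathfrak l}$ is $\iota$-mixed \cite{Laf,Del12}. By \cite[3.4.1]{Del80}, $\mathcal L$ has a nonzero lisse quotient $\mathcal L'$ on $U_{\mathfrak l}$ that is $\iota$-pure of weight $w$, where $w$ is the largest weight of $\mathcal L$. The pushout of (\ref{eq:ext}) gives a nonzero Frobenius invariant class in the geometric cohomology group $H^1(U_{\overline{\mathfrak l}},\mathcal L')$. This group has weights at least $w+1$ \cite[3.3.5 and 3.3.10]{Del80}, so $w\leqslant-1$. All the eigenvalues of Frobenius on $\mathcal L_a$ therefore have negative weight, and their product is not a root of unity.

Thus $\det\Lambda$ has infinite image, and $K_\infty$ contains a $\Z_p$-extension of $K$. By class field theory such an extension is ramified at some prime above $p$, and by \cite[\S3.1]{Tate} it is deeply ramified there.
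\end{proof}

\section{Proof of the Main Theorem}

To combine Theorems \ref{thm:large} and \ref{thm:etale}, we use the postcritical divisor to construct a factor of large topological degree. We extend $K$ whenever it is convenient.

\begin{lemma}\label{lem:factor}
Let $f$ be a finite endomorphism of degree $d$ of a normal projective variety $X$. Suppose that $D$ is a prime divisor with $f(D)=D$ and $f^{-1}(D)\neq D$. Then there are a normal projective variety $Z$ of positive dimension, a dominant rational map $\pi\colon X\dashrightarrow Z$ with geometrically irreducible generic fiber, and a finite endomorphism $g$ of $Z$ of large topological degree, such that $g\circ\pi=\pi\circ f$.
\end{lemma}
\begin{proof}
The space $\operatorname{Cl}(X)_{\Q}$ is finite-dimensional by the Mordell--Weil and N\'eron--Severi theorems, and $f_*f^*=d$ on it. So $f^*=d\,f_*^{-1}$. Since $f_*D=\deg(f|_D)D$, we get
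\[
f^*D\sim_{\Q}qD,\qquad q=d/\deg(f|_D).
\]
Write $f^*D=mD+D'$, where $m\geqslant1$ and $D'$ is a nonzero effective divisor not containing $D$. Then $D'\sim_{\Q}(q-m)D$. Hence $q>1$, and the ring $R$ of regular functions on $X\setminus D$ contains a nonconstant function.

The ring $R$ is integrally closed in $K(X)$, so its fraction field is algebraically closed in $K(X)$. This fraction field is also stable under $f^*$. Indeed, suppose that $r\in R$ has poles bounded by $jD$. After increasing $j$, there is a function $s$ with divisor $jf^*D-jqD$, and both $s$ and $s\cdot f^*r$ lie in $R$. We thus obtain $\pi\colon X\dashrightarrow Z$ with geometrically irreducible generic fiber, and a rational self-map $g$ of $Z$ with $g\circ\pi=\pi\circ f$. For the model $Z$ we take the \emph{Chow reduction}, that is, the normalization of the closure of the family of general fibers in the Chow variety of $X$. On this model, $g$ is a finite morphism by a theorem of Nakayama \cite[Theorem 4.19]{Nak}; see \cite[Theorem 7.2]{MZ} for the form used here.

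It remains to bound the dynamical degree. Since $\pi$ is defined in codimension one, it induces a map $\pi^*\colon\operatorname{Pic}(Z)_{\Q}\to\operatorname{Cl}(X)_{\Q}$. Since $f$ is finite, $f^*\pi^*=\pi^*g^*$. Let $H$ be very ample on $Z$. After clearing denominators, the composite of $\pi$ with the embedding by $H$ is given by elements of $R$. Hence $jD-\pi^*H$ is an effective class for some $j$. The class $H_n=(g^*)^{-n}H=(\deg g)^{-n}g^n_*H$ is ample. Taking degrees with respect to an ample divisor $H_X$ on $X$, we find
\[
\deg\pi^*H_n=d^{-n}\deg f^n_*\pi^*H\leqslant jd^{-n}\deg f^n_*D=O(q^{-n}).
\]
We claim that $\deg\pi^*N>0$ for every nonzero nef class $N\in N^1(Z)_{\mathbb R}$. Resolve $\pi$ by a smooth projective variety $X'$. The pullback of $N$ to $X'$ is nef and nonzero, so it has positive degree with respect to an ample divisor $H'$. Some multiple of the pullback of $H_X$ exceeds $H'$ by an effective divisor. Replacing the factors $H'$ one at a time proves the claim. By compactness, $\deg N=O(\deg\pi^*N)$ on the nef cone. Hence $\deg H_n=O(q^{-n})$, so $\delta_{\dim Z-1}(g)\leqslant(\deg g)/q<\deg g$.
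\end{proof}

\begin{proposition}\label{prop:general}
Let $f$ be a finite PCF endomorphism of degree at least $2$ of a normal projective variety $X$. There is a dense open set $X_0\subseteq X$ such that for every $a'\in X_0(\Kb)$, the preimage field of $a'$ is deeply ramified above some prime.
\end{proposition}
\begin{proof}
Let $P$ be the union of the prime divisors over which some iterate of $f$ is ramified. There are finitely many of these, and $f(P)\subseteq P$. If $f^{-1}(P)=P$, then $f$ restricts to a finite endomorphism of $X\setminus P$ that is \'etale in codimension one. In this case Theorem \ref{thm:etale} applies.

Suppose that $f^{-1}(P)\neq P$. This remains true for every iterate. Pass to an iterate that sends each component of $P$ to a fixed component. If every fixed component $D$ had $f^{-1}(D)=D$, then every component would be fixed and we would have $f^{-1}(P)=P$. So Lemma \ref{lem:factor} applies, and gives $\pi\colon X\dashrightarrow Z$ and $g$.

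Choose a dense open set $X_0$ over which every $f^n$ is \'etale, and on which $\pi$ is a smooth morphism to the smooth locus of $Z$. Consider $X_n=X_0\times_{Z,g^n}Z$. It is smooth over the second factor $Z$, with geometrically irreducible generic fiber, so it is a normal variety. It is also finite over $X_0$. The rational map $(f^n,\pi)$ therefore extends to a finite surjective morphism
\begin{equation}\label{eq:onto}
f^{-n}(X_0)\longrightarrow X_n
\end{equation}
over $X_0$. Thus $X_n\to X_0$ is a normal intermediate cover of an \'etale cover, and so is \'etale. By flat descent, every $g^n$ is \'etale over the open set $\pi(X_0)$.

It follows that $U=\bigcup_{n\geqslant0}g^{-n}(\pi(X_0))$ is a smooth open subset of $Z$, that $g^{-1}(U)\subseteq U$, and that $g^{-1}(U)\to U$ is finite \'etale. By Theorem \ref{thm:large}, the preimage field of $\pi(a')$ under $g$ is deeply ramified above some prime. The map (\ref{eq:onto}) sends $f^{-n}(a')$ onto $g^{-n}(\pi(a'))$, so this field is contained in the preimage field of $a'$.
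\end{proof}

To reach an arbitrary base point, we restrict $f$ to a component of the closure of its backward orbit.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The sequence $\#f^{-n}(a)$ is nondecreasing. If it is bounded, then $f\colon f^{-n-1}(a)\to f^{-n}(a)$ is a Galois equivariant bijection for large $n$, so $K_\infty/K$ is finite.

Suppose that it is unbounded. The Zariski closure of $\bigcup_{n\geqslant n_0}f^{-n}(a)$ is independent of $n_0$ for large $n_0$. Call it $Y_\infty$. Then $f(Y_\infty)=Y_\infty$, so some iterate $f^r$ maps each irreducible component of $Y_\infty$ onto itself. If $f^r$ were birational on every component, it would induce an automorphism of the normalization of $Y_\infty$. Then $\#f^{-n_0-rn}(a)$ would be at most the number of points of the normalization above $f^{-n_0}(a)$, contrary to assumption. So $f^r$ has degree at least $2$ on some component $Y$.

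The restriction of $f^r$ to $Y$ is again PCF; see \cite{DLTW} for results of this kind. To check it, apply Lemma \ref{lem:strata} to a dense open set over which all iterates of $f$ are \'etale. Let $Y^\circ$ be a smooth dense open subset of $Y$ contained in one stratum. The reduced preimage of $Y^\circ$ under $f^{rn}$ is \'etale over $Y^\circ$, and its intersection with $Y$ is one of its components. So every $f^{rn}|_Y$ is \'etale over $Y^\circ$.

We may therefore apply Proposition \ref{prop:general} to the normalization of $Y$. Since $T_\infty(f,a)\cap Y$ is dense in $Y$, we can choose a point $a'\in T_\infty(f,a)\cap Y^\circ$ in the resulting open set. Its iterated preimages in $Y$ are smooth points, so they agree with its preimages in the normalization. They lie in $T_\infty(f,a)$ and generate a field that is deeply ramified above some prime. The same is then true of $K_\infty$.

Finally, the fibers of $f$ have at most $d$ points, so no prime greater than $d$ divides any $[K_n:K]$. A wildly ramified prime thus has residue characteristic at most $d$.
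\end{proof}

\appendix
\section{Appendix}

\subsection{An Estimate for Twisted Galois Invariants}

Let $L$ and $c$ be as in Section \ref{sec:disks}. The following is a quantitative form of Tate's theorem that $\C_v(1)$ has no Galois invariants \cite{Tate}.

\begin{lemma}\label{lem:tate}
There are constants $b_0$ and $c_1$, depending only on $L$ and $k$, with the following property. Let $b\geqslant b_0$, let $F=L(\mu_{p^b})$, let $T$ be an $F$-vector space of dimension $k$, and let $\nu$ be a $G_F$-invariant ultrametric norm on $T\otimes_F\C_v$. Then for all $\eta\in T\otimes_F\C_v$,
\[
\nu(\eta)\leqslant p^{b+c_1}\sup_{\sigma\in G_F}\nu\bigl(\chi(\sigma)\sigma\eta-\eta\bigr).
\]
\end{lemma}
\begin{proof}
We use Ax's theorem \cite{Ax} in the following form. If $F'$ is algebraic over $\Q_p$, if $\epsilon>0$, and if $z\in\C_v$ satisfies $|\sigma z-z|\leqslant\epsilon$ for all $\sigma\in G_{F'}$, then $z$ is within $p^3\epsilon$ of an element of $F'$.

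First let $k=1$. The field $L\cap\Q_p(\mu_{p^\infty})$ has bounded different, so it lies in $\Q_p(\mu_{p^{b_0}})$ for some $b_0\geqslant2$. For $b\geqslant b_0$, choose $\gamma\in G_F$ with $\chi(\gamma)=1+p^b$, and put $\partial=\chi(\gamma)\gamma-1$. We have
\[
\Z_p[\mu_{p^\infty}]=\Z_p[\mu_{p^b}]\oplus\bigoplus_{n>b}R_n,
\]
where $R_n$ is spanned by the primitive $p^n$th roots of unity. On the first summand, $\partial=p^b$. On each primitive $p^n$th root of unity, $\gamma^{p^{n-1-b}}$ acts as multiplication by a primitive $p$th root of unity. Hence $p(\gamma-1)^{-1}$ preserves $R_n$, and since $b\geqslant2$, so does $p\partial^{-1}$. Thus $p^b\partial^{-1}$ preserves $\Z_p[\mu_{p^\infty}]$, and therefore $\Oc_L[\mu_{p^\infty}]$. By the bound on the different, this ring contains $p^c\Oc_{L(\mu_{p^\infty})}$. It follows that
\[
|z'|\leqslant p^{b+c+1}|\partial z'|\quad\text{for all }z'\in L(\mu_{p^\infty}).
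\]
Now suppose that $z\in\C_v$ and $|\chi(\sigma)\sigma z-z|\leqslant\epsilon$ for all $\sigma\in G_F$. Ax's theorem gives $z'\in L(\mu_{p^\infty})$ with $|z-z'|\leqslant p^3\epsilon$. Then $|\partial z'|\leqslant p^3\epsilon$, so $|z|\leqslant p^{b+c+4}\epsilon$.

For general $k$, it is enough to find an $F$-basis $e_1,\dots,e_k$ of $T$ such that
\[
\nu\Bigl(\sum z_ie_i\Bigr)\geqslant p^{-c'}\max_i|z_i|\nu(e_i)\quad\text{for all }z_i\in\C_v,
\]
with $c'$ depending only on $k$. We can then argue coordinate by coordinate. Suppose that $e_1,\dots,e_{i-1}$ satisfy this inequality. Take $e\in T$ at distance $\delta>0$ from their $\C_v$-span, and choose $w$ in that span with $\nu(e-w)\leqslant p\delta$. Then $\nu(\sigma w-w)\leqslant p\delta$ for all $\sigma\in G_F$. Ax's theorem, applied to the coordinates of $w$, gives an $F$-rational vector $w'$ in the span with $\nu(w-w')\leqslant p^{c'+4}\delta$. Put $e_i=e-w'$. Then $\nu(e_i)\leqslant p^{c'+4}\delta$, so the inequality holds for $e_1,\dots,e_i$ with $2c'+4$ in place of $c'$.
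\end{proof}

\subsection{Liftable Points Form a Semialgebraic Set}

We use Robinson's quantifier elimination for algebraically closed valued fields \cite{Rob}: every subset of $\C_v^n$ that is definable with parameters in the language of valued fields is semialgebraic.

\begin{lemma}\label{lem:semialg}
Let $Y\subseteq\mathbb A^n_L$ be a closed subset of pure dimension $k$ whose ideal is generated by polynomials $P=(P_1,\dots,P_r)$ over $\Oc_L$. Let $J\geqslant1$, and let $Y_0\subseteq Y(\Oc)$ be a semialgebraic set at each point of which some minor of $dP$ of size $n-k$ has absolute value at least $p^{-J}$. Then the points of $Y_0$ that lift to $Y(A_c)$ form a semialgebraic set.
\end{lemma}
\begin{proof}
Put $I_c=p^{-c}\Oc\varpi$, the kernel of $A_c\to\Oc$. Let $z\in Y_0$ and let $\tilde z\in A_c^n$ be any lift. Then $z$ lifts to $Y(A_c)$ if and only if $P(\tilde z)$ vanishes in the module $N=I_c^r/dP_z(I_c^n)$. The module $N$ is the direct sum of a free module and a torsion module killed by $p^J$. Since $Y$ is smooth at $z$, the point $z$ lifts to $Y(B)$, so the class of $P(\tilde z)$ is torsion. This class therefore vanishes if and only if it lies in $p^JN$. We have $p^JA_c\cap I_c=p^JI_c$. Hence $z$ lifts to $Y(A_c)$ if and only if $P=0$ has a solution in $A_c/p^J$ whose image in $(\Oc/p^J)^n$ is the reduction of $z$.

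It remains to see that this condition is definable. Let $p^\flat\in\Oc^\flat$ be a compatible system of $p$-power roots of $p$. Since $[p^\flat]-p$ lies in $\ker\vartheta$, the element $[p^\flat]$ is nilpotent in $A/p^J=W_J(\Oc^\flat)/\varpi^2$. For large $s$, it follows that $A/p^J$ is the quotient of
\[
W_J\bigl(\Oc^\flat/(p^\flat)^{p^s}\bigr)\cong W_J(\Oc/p)
\]
by a principal ideal. In these coordinates, $\vartheta(z_0,\dots,z_{J-1})=\sum_ip^iz_i^{p^{s-i}}$ modulo $p^J$. The ring $A_c/p^J$ is in turn the quotient of the square-zero extension $A/p^J\oplus\Oc/p^J$ by the ideal of pairs $(y\varpi,-p^c\vartheta(y))$. Thus elements of $A_c/p^J$ are represented by $(J+1)$-tuples from $\Oc$, and equality, the ring operations and $\vartheta$ are all definable. So is our condition.
\end{proof}

\subsection{Finite Covers Along Strata}

The last lemma is a standard consequence of Whitney stratification.

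\begin{lemma}\label{lem:strata}
Let $X$ be a normal complex variety and let $X^\circ$ be a dense Zariski open subset. There is a partition of $X$ into finitely many smooth, connected, locally closed subvarieties $S$ with the following property. If $Y\to X$ is a finite surjective morphism from a normal variety that is \'etale over $X^\circ$, then the reduced preimage of each $S$ is \'etale over $S$. If $Y\to X$ is Galois, or is an inverse limit of such Galois covers, then the stabilizers of the points above $S(\C)$ are all conjugate.
\end{lemma}
\begin{proof}
Take an algebraic Whitney stratification of $X$ in which $X^\circ$ is a union of strata. By the Thom--Mather theorem \cite[Part I, Chapter 1]{GM}, the pair $(X,X^\circ)$ is locally topologically trivial along each stratum $S$, with conical normal slices. Since $Y$ is normal, the points of $Y$ above $x\in S$ correspond to the connected components of the preimage of $\mathcal N\cap X^\circ$, where $\mathcal N$ is a small product neighborhood of $x$. Local triviality identifies these components for nearby points of $S$. So the preimage of $S$ is a topological covering of $S$, and with its reduced structure it is \'etale over $S$.

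In the Galois case, the stabilizers above $x$ are the conjugates of the image of $\pi_1(\mathcal N\cap X^\circ)$. This conjugacy class is locally constant along $S$, and hence constant. The statement for inverse limits follows by compactness.
\end{proof}

\end{document}
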